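# The Popov–Pommerening conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Popov and Pommerening conjectured that if an observable subgroup $H$ of a reductive group $G$ is normalized by a maximal torus, then $k[G]^H$ is finitely generated. We give an explicit counterexample in $SL_{10}$, valid over every field. In characteristic zero we show that the conjecture fails for every simple group of rank at least $9$, and also in types $B_8$, $C_5,\dots,C_8$, $E_7$ and $E_8$. In $SL_n$ it fails for almost all unipotent subgroups generated by root subgroups, as $n\to\infty$.

## 1. Introduction

Let $G$ be a reductive group and $H$ a closed subgroup, acting on $k[G]$ by right translations. By the transfer principle, $k[X]^H$ is finitely generated for every affine $G$-variety $X$ if and only if $k[G]^H$ is. An observable subgroup with this property is called a *Grosshans subgroup*. Here "observable" means that $G/H$ is quasi-affine, which holds for every unipotent $H$.

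Nagata's solution of Hilbert's fourteenth problem [Na] shows that unipotent subgroups need not be Grosshans. In the late 1970s, Popov and Pommerening proposed the following sufficient condition (see [Be, Conjecture 1.1], [Ar, §2.2]).

**Conjecture.** *Every observable subgroup of $G$ normalized by a maximal torus is a Grosshans subgroup.*

### Previous results

The conjecture was known in the following cases. See [Be] for the history and further references.

- Unipotent radicals of parabolic subgroups (Hochschild–Mostow [HM], Grosshans [G1]).
- Groups of type $A_n$ with $n\le4$, $B_2$ and $G_2$ (Tan; see [Ta], [Be]).
- Spaces $G/H$ of complexity at most one (Knop [Kn]).
- Subgroups of a maximal unipotent subgroup $U$ that omit a linearly independent set of roots (Grosshans). These include $U'=[U,U]$, whose invariant theory was developed by Panyushev [P1, P2].
- In $SL_n$: the families of Pommerening [Po], the unipotent subgroups normalized by a Borel subgroup (A'Campo-Neuen), and more generally the left or right Borel-regular subgroups (Bérczi [Be]). Bérczi also treats some subgroups of the other classical groups.

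To my knowledge, no counterexample was known in any characteristic.

### New results

Put
$$H_m=\left\{\begin{pmatrix}1_m&X\\0&1_m\end{pmatrix}:\ X\in \mathrm{Mat}_m,\quad X_{11}=\dots=X_{mm}=0\right\}\subset SL_{2m}.$$
This is a commutative unipotent group normalized by the diagonal torus.

**Theorem A.** *Over any field $k$, the algebra $k[SL_{10}]^{H_5}$ is not finitely generated. Neither is the algebra of $H_5$-invariant polynomials on $\mathrm{Mat}_{10}$.*

**Theorem B.** *Let $k$ be algebraically closed of characteristic zero. Every simple group of type*
$$A_n\ (n\ge9),\quad B_n\ (n\ge8),\quad C_n\ (n\ge5),\quad D_n\ (n\ge9),\quad E_7\quad\text{or}\quad E_8$$
*has a unipotent subgroup that is normalized by a maximal torus and is not Grosshans.*

For a partial order $\prec$ on $\{1,\dots,n\}$, let $H_\prec\subset SL_n$ be generated by the root subgroups in the positions $(i,j)$ with $i\prec j$. These are all the connected unipotent subgroups normalized by the diagonal torus.

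**Theorem C.**

1. *In characteristic zero, $H_m$ is Grosshans in $SL_{2m}$ if and only if $m\le4$.*
2. *In any characteristic, the proportion of partial orders on $\{1,\dots,n\}$ for which $H_\prec$ is Grosshans tends to $0$ as $n\to\infty$.*

In characteristic zero, these results and Tan's leave eighteen Dynkin types undecided: $A_5$–$A_8$, $B_3$–$B_7$, $C_3$, $C_4$, $D_4$–$D_8$, $E_6$ and $F_4$.

### Method

Panyushev describes the $[U,U]$-invariants in every simple $G$-module ([P1, Theorem 1.6], [P2, Theorem 1.2]). In §2 we extend this description to torus-stable subgroups between $[N,N]$ and $N$, where $N$ is the unipotent radical of a parabolic subgroup. A quotient of the resulting algebra is a ring of sections on an incidence variety. In our examples this variety has a fibration whose generic fibre is a complete curve of positive genus, or a projective bundle over one.

The obstructions on the fibre are classical. One is a non-torsion line bundle of degree zero, as in Rees [Re]; compare the role of elliptic fibrations in Totaro's work [To]. The other is a flat unitary bundle with infinite monodromy, as in Mumford's example [Ha, I.10].

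The proof of Theorem A is complete by the end of §4.

## 2. Invariants of subgroups between $[N,N]$ and $N$

### Conventions

All our groups are defined over the prime field. Taking invariants commutes with field extension, and finite generation is unaffected by it. We may therefore take $k$ to be any convenient algebraically closed field of the given characteristic.

We take $G$ semisimple and simply connected. This suffices for Theorem B: for an isogeny $G\to\bar G$, the algebra $k[G]^H$ is the integral closure of $k[\bar G]^H$ in a finite field extension, so it is finitely generated if $k[\bar G]^H$ is.

Fix opposite Borel subgroups $B=TU$ and $B^-=TU^-$. Let $\alpha_i$, $\varpi_i$ and $x_i:k\to U$ be the simple roots, fundamental weights and simple root subgroups, numbered as in Bourbaki. For $\lambda=\sum\lambda_i\varpi_i$ put
$$V(\lambda)=\{f\in k[G]: f(bg)=\lambda(b)f(g)\text{ for all }b\in B^-\},\qquad R(H)=\bigoplus_\lambda V(\lambda)^H .$$
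The space $V(\lambda)$ is zero unless $\lambda$ is dominant.

A commutative algebra with a rational $G$-action is finitely generated if and only if its algebra of $U^-$-invariants is [G2, Theorems 9.4 and 16.2]. Applying this to the left action on $k[G]^H$, we see that **a unipotent subgroup $H$ is Grosshans if and only if $R(H)$ is finitely generated.**

Fix a set $I$ of nodes of the Dynkin diagram. Let $P=LN\supset B$ be the parabolic subgroup whose Levi factor $L\supset T$ has simple roots $\alpha_j$, $j\notin I$. Let $L'$ be the derived group of $L$.

The next lemma is a parabolic form of Zhelobenko's indicator system [Zh].

**Lemma 2.1.** *Restriction to $P$ identifies $V(\lambda)$ with the space of $f\in k[P]$ such that:*

(a) *$f(bg)=\lambda(b)f(g)$ for $b\in B^-\cap L$;*

(b) *for all $i\in I$ and $g\in P$, the polynomial $s\mapsto f(x_i(s)g)$ has degree at most $\lambda_i$.*

*Proof.* The space $V(\lambda)$ consists of the sections of a line bundle on $B^-\backslash G$. The functions satisfying (a) are its sections over the open set $B^-\backslash B^-P$. The divisors in the complement of this set are the closures of the Bruhat cells $B^-\backslash B^-s_iB$ with $i\in I$.

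The union of such a cell with the big cell is $\mathbb P^1\times U^{(i)}$, where $U^{(i)}$ is the unipotent radical of the minimal parabolic subgroup of $\alpha_i$. Here the big cell consists of the points $B^-x_i(s)u$ with $u\in U^{(i)}$, and the line bundle is the pullback of $\mathcal O_{\mathbb P^1}(\lambda_i)$. So a section extends across this divisor exactly when $\deg_s f(x_i(s)u)\le\lambda_i$ for all $u$.

By normality, (a) and (b) imply that $f$ extends to $G$. Conversely, if $f\in V(\lambda)$, the same degree bound applied to its right translates gives (b). ∎

**Corollary 2.2.** *Let $H\subset U$ be generated by root subgroups. If $H$ is Grosshans in $G$, then $H\cap L$ is Grosshans in $L'$.*

*Proof.* We show that restriction to $L'$ maps $R(H)$ onto the corresponding algebra for $H\cap L\subset L'$. Take an element $f_0$ of the latter, of weight $\lambda=\sum_{j\notin I}\lambda_j\varpi_j$. Extend it to $L=TL'$ by (a), and then to $P$ by $f(ln)=f_0(l)$. The polynomials in (b) are constant, so $f\in V(\lambda)$. Since $H=(H\cap L)(H\cap N)$, the function $f$ is $H$-invariant. ∎

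### The subgroups $H_\Phi$

The *level* of a root is the sum of its coefficients at the $\alpha_i$ with $i\in I$. Let $N_2$ be the product of the root subgroups of level at least $2$. In characteristic zero, $N_2=[N,N]$.

The vector group $N/N_2$ is an $L$-module $\bigoplus_{i\in I}\mathfrak g_i$, where $\mathfrak g_i$ is the sum of the root spaces of level one involving $\alpha_i$. The image $e_i$ of $x_i(1)$ is a lowest weight vector of $\mathfrak g_i$. In positive characteristic we need this only for a maximal parabolic subgroup of $SL_n$, where it is evident.

For each $i\in I$, choose a set $\Phi_i$ of roots of $\mathfrak g_i$. Let $H=H_\Phi$ be the product of the root subgroups of $N$ whose roots lie in no $\Phi_i$. It is a normal subgroup of $N$, normalized by $T$, and
$$N/H=W=\bigoplus_{i\in I}W_i,\qquad W_i=k^{\Phi_i}.$$
For $l\in L$, let $p_i(l)\in W_i$ be the projection of $l^{-1}\cdot e_i$. Left multiplication by $x_i(s)$ acts on $P/H=L\times W$ by
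$$(l,z)\longmapsto(l,\ z+s\,p_i(l)).$$

Let $Y=(B^-\cap L)\backslash L$ be the flag variety of $L$. Its Picard group is $\Lambda=\bigoplus_{j\notin I}\mathbb Z\varpi_j$, and we write line bundles additively. Since $e_i$ is a lowest weight vector, $p_i$ is a $W_i$-valued section of the line bundle
$$\mu_i=-\sum_{j\notin I}\langle\alpha_i,\alpha_j^\vee\rangle\,\varpi_j .$$

For $\lambda\in\Lambda$ and $c_i\in\mathbb Z$, Lemma 2.1 now gives
$$V\Big(\lambda+\sum_{i\in I}c_i\varpi_i\Big)^H=\Big\{f\in H^0(Y,\lambda)\otimes k[W]:\ \deg_s f(y,z+s\,p_i(y))\le c_i\ \text{ for all } i\in I\Big\}. \tag{1}$$
These identifications are compatible with products. When $P=B$ and $H=U'$, the variety $Y$ is a point and (1) is Panyushev's description.

## 3. An obstruction to finite generation

For a set $J$ of nodes of $L$, let $Y_J$ be the partial flag variety of $L$ with Picard group $\Lambda_J=\bigoplus_{j\in J}\mathbb Z\varpi_j$. Choose $J_0\subset J$, where $J$ contains every node of $L$ adjacent to $I$. The sections $p_i$ are then defined on $Y_J$.

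Assume that $\dim W_i\ge3$ and that the zero locus of each $p_i$ has codimension at least $2$. Let $Y^\circ\subset Y_J$ be the complement of these zero loci, and put
$$Z=\Big\{(y,(\Pi_i))\in Y^\circ\times\prod_{i\in I}\mathrm{Gr}(2,W_i):\ p_i(y)\in\Pi_i\text{ for all } i\Big\},\qquad S=Y_{J_0}\times\prod_{i\in I}\mathrm{Gr}(2,W_i).$$
Let $\psi:Z\to S$ be the natural map.

On $Y^\circ$ let $Q_i=W_i/\langle p_i\rangle$, a vector bundle of rank at least $2$. Then $Z$ is the fibre product of the bundles of lines in the $Q_i$. In particular, $Z$ is smooth and irreducible.

**Proposition 3.1.** *Suppose $\psi$ is dominant, with generic fibre $F$. If $H_\Phi$ is Grosshans, then the $k(S)$-algebra*
$$R_F=\bigoplus_{\nu\in\Lambda_{J\setminus J_0}}H^0(F,\nu)$$
*is finitely generated.*

*Proof.* The algebra $R_J=\bigoplus_{\lambda\in\Lambda_J}V(\lambda)^H$ is a quotient of $R(H)$, because $\Lambda_J$ cuts out a face of the dominant cone. So $R_J$ is finitely generated.

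By (1) with all $c_i=0$, the elements of $R_J$ are the polynomials in $z$ that are invariant under translation along every $p_i(y)$. Sections extend across codimension $2$. Hence the part of $V(\lambda)^H$ of multidegree $m=(m_i)$ in $z$ is
$$H^0\Big(Y^\circ,\ \lambda\otimes\bigotimes_i\operatorname{Sym}^{m_i}Q_i^\vee\Big).$$
Let $g_i$ be the Plücker class of $\mathrm{Gr}(2,W_i)$. The dual of the tautological line $\Pi_i/\langle p_i\rangle\subset Q_i$ has class $g_i-\mu_i$. So the space above equals
$$H^0\Big(Z,\ \lambda+\sum_i m_i(g_i-\mu_i)\Big). \tag{2}$$
The space (2) is zero if some $m_i<0$. Summing over all $\lambda$ and $m$ gives
$$R_J\cong\bigoplus_{\nu\in\Lambda_{J\setminus J_0}}\ \bigoplus_{D\in\operatorname{Pic}S}H^0(Z,\nu+\psi^*D).$$

Trivialize a basis of $\operatorname{Pic}S$ at the generic point of $S$. Restriction to $F$ then defines a ring homomorphism $R_J\to R_F$.

Every section on $F$ extends to the preimage of an affine open set $\{\sigma\ne0\}\subset S$, where $\sigma$ is a section of an ample line bundle. After multiplication by a power of $\sigma$, it extends to $Z$. Thus the image of $R_J$ spans $R_F$ over $k(S)$, and $R_F$ is finitely generated. ∎

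**Lemma 3.2.** *Let $h,h'$ be line bundles of positive degree on an integral projective curve $F$ over a field. Suppose that $H^0(F,uh+vh')=0$ whenever $(u,v)\ne(0,0)$ and $\deg(uh+vh')=0$. Then $\bigoplus_{u,v\in\mathbb Z}H^0(F,uh+vh')$ is not finitely generated.*

*Proof.* Line bundles of negative degree have no sections. By Riemann–Roch, every line bundle of positive degree has an effective multiple. So the cone generated by the degrees $(u,v)$ of nonzero homogeneous elements is an open half-plane together with the origin. This cone is not closed, and therefore not finitely generated. ∎

## 4. Proof of Theorem A

We may assume that $k^\times$ contains an element $q$ of infinite order. Let $x$ and $y$ be homogeneous coordinates on the two factors of $\mathbb P^2\times\mathbb P^2$.

**Lemma 4.1.** *Fix an integer $n\ne0$. Take general linear forms $\ell_1(x),\dots,\ell_5(x)$ and $\ell'_1(y),\dots,\ell'_5(y)$. Then three general linear combinations of the five products $\ell_j\ell'_j$ define a curve $C\subset\mathbb P^2\times\mathbb P^2$ with $H^0(C,\mathcal O(n,-n))=0$.*

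*Proof.* The forms and the coefficients of the combinations range over an affine space. Over the open set where the zero scheme has dimension one, these complete intersections form a flat projective family. By semicontinuity it suffices to give one example. We use a triangle familiar from the theory of skew polynomial rings [ATV].

In the sequence
$$x_1y_2,\quad x_1y_3,\quad x_2y_3,\quad q\,x_2y_1,\quad x_3y_1,\quad x_3y_2,$$
consecutive terms share a variable. So the five consecutive differences have the form $\ell_j\ell_j'$. Their span contains
$$x_1y_2-q\,x_2y_1,\qquad x_1y_3-x_3y_1,\qquad x_2y_3-x_3y_2 .$$
Let $C$ be the zero scheme of these three forms.

As a linear system in $y$, they have determinant $(1-q)x_1x_2x_3$. Solving the system shows that $C$ is supported on three copies of $\mathbb P^1$:
$$\{x_1=0,\ y=x\},\qquad\{x_2=0,\ y=x\},\qquad\{x_3=0,\ y=(x_1,qx_2,0)\}.$$
The complete intersection $C$ has degree $3$ with respect to $\mathcal O(1,0)$, so each component has multiplicity one. Being Cohen–Macaulay, $C$ is reduced.

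In the displayed parametrizations, a section of $\mathcal O(n,-n)$ is given by three constants $c_1,c_2,c_3$. Agreement at $x=(0,0,1)$ gives $c_1=c_2$. Agreement at $x=(1,0,0)$ gives $c_2=c_3$. Agreement at $x=(0,1,0)$ gives $c_3=q^{-n}c_1$. Since $q^n\neq1$, the section is zero. ∎

Now let $G=SL_{10}$ and $I=\{5\}$. Then $N=\mathfrak g_5=\mathrm{Mat}_5$. Let $\Phi_5$ consist of the five diagonal positions, so that $H_\Phi=H_5$. Take
$$J=\{2,4,6,8\},\qquad J_0=\{2,8\}.$$
A point of $Y_J$ is a pair of flags
$$\langle a\rangle\subset A\subset k^5,\qquad\langle b\rangle\subset A'\subset(k^5)^*,\qquad \dim A=\dim A'=3,$$
and its image in $Y_{J_0}$ is $(A,A')$. The classes $h=\varpi_4$ and $h'=\varpi_6$ are the hyperplane classes of $a$ and $b$.

The $L$-orbit of $e_5$ consists of the rank-one matrices $a\otimes b$. Hence
$$p=(a_1b_1,\dots,a_5b_5). \tag{3}$$
The zero locus of $p$ has codimension $5$.

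Choose bases of $A$ and $A'$. The coordinates $a_j$ and $b_j$ then become linear forms $\ell_j$ and $\ell_j'$ on $k^3$, and every general tuple of forms arises in this way. The condition $p\in\Pi$ is given by three linear combinations of the products $\ell_j\ell_j'$.

Let $S^\circ\subset S$ be the open set on which:

- any three of the $\ell_j$ are independent;
- any three of the $\ell_j'$ are independent;
- the three equations define a curve.

At any point of $\mathbb P(A)\times\mathbb P(A')$, at most two of the $\ell_j$ and at most two of the $\ell_j'$ vanish. So $p$ has no zeros there. Consequently, over $S^\circ$ the map $\psi$ is a flat *projective* family of complete intersection curves, on which $\deg h=\deg h'=3$.

By Lemma 4.1, $S^\circ$ is nonempty, and for each $n\ne0$ some fibre has no nonzero section of $n(h-h')$. By semicontinuity,
$$H^0(F,n(h-h'))=0\qquad\text{for all }n\ne0.$$
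The curve $F$ is integral because $Z$ is. Lemma 3.2 and Proposition 3.1 now show that $H_5$ is not Grosshans.

Finally, inverting the determinant in $k[\mathrm{Mat}_{10}]^{H_5}$ gives $k[GL_{10}]^{H_5}\cong k[SL_{10}]^{H_5}[t^{\pm1}]$. So $k[\mathrm{Mat}_{10}]^{H_5}$ is not finitely generated either. ∎

**Remark 4.2.** The failure is already visible in the weights. Consider the cone generated by the pairs $(\lambda,\chi)$ such that $V(\lambda)$ has a nonzero $H_5$-fixed vector of weight $\chi$. The degree $m$ of such a vector in $z$ is the coefficient of $\alpha_5$ in $\lambda-\chi$. By (2), a face of this cone maps linearly onto the non-closed cone of Lemma 3.2. So the cone of weights is not polyhedral.

## 5. Proof of Theorem B

In this section $\operatorname{char}k=0$. By Corollary 2.2 and Theorem A, it remains to treat $B_8$, $D_9$, $E_7$ and $C_5$.

### Types $B_8$ and $D_9$

Take $I=\{5\}$. Then $\mathfrak g_5=k^5\otimes M$, where $M$ is an orthogonal space of dimension $7$ or $8$. In weight coordinates, its quadratic form is
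$$b_1b_2+b_3b_4+b_5^2+b_6b_7\qquad\text{or}\qquad b_1b_2+b_3b_4+b_5b_6+b_7b_8 .$$
The orbit of $e_5$ consists of tensors $a\otimes b$ with $b$ isotropic. Choose $\Phi_5$ so that $p$ is again given by (3). Its components have no common divisor.

Put $J_0=\{2,8\}$ in type $B_8$ and $J_0=\{2,8,9\}$ in type $D_9$, and let $J=J_0\cup\{4,6\}$. Then $Y_J$ and $Y_{J_0}$ are as in §4, except that $A'$ is now an isotropic $3$-space in $M$.

Rescaling the $\ell_j'$ does not change the span of the $\ell_j\ell_j'$. So the proof in §4 applies verbatim once we check the following: for general forms $\ell'_1,\dots,\ell'_5$, there is an isotropic embedding $k^3\to M$ whose first five coordinates are nonzero multiples of them.

Let $\theta=\ell_1'\ell_2'+\ell_3'\ell_4'$. It defines a smooth conic that is not tangent to the line $\ell_5'=0$.

- In type $B_8$, the form $\theta+(t\ell_5')^2$ is degenerate for some $t\ne0$. It therefore equals $-\ell_6'\ell_7'$ for some linear forms $\ell_6',\ell_7'$.
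- In type $D_9$, the form $\theta$ factors modulo $\ell_5'$. Hence $\theta=-\ell_5'\ell_6'-\ell_7'\ell_8'$ for some linear forms $\ell_6',\ell_7',\ell_8'$.

In both cases these forms give the required embedding.

### Type $E_7$

Take $I=\{2,7\}$. Then $L'=SL_6$, and the nodes $1,3,4,5,6$ correspond to the members of a flag $V_1\subset\dots\subset V_5\subset k^6$. We have $\mu_2=\varpi_4$ and $\mu_7=\varpi_6$. The roots of $\mathfrak g_2$ index the $20$ Plücker coordinates of $V_3$, and the roots of $\mathfrak g_7$ index the $6$ coordinates of $V_5$.

Let $\Phi_2$ index the six Plücker coordinates $[j,j+1,j+2]$, $j\in\mathbb Z/6$. Let $\Phi_7$ index any five coordinates of $V_5$. Distinct Plücker coordinates define distinct prime divisors, so the codimension hypothesis of §3 holds. Take $J=\{1,4,6\}$ and $J_0=\{1\}$, and put $h=\varpi_4$, $h'=\varpi_6$.

Fix a general $V_1$. After rescaling the coordinates, it is spanned by $(1,\dots,1)$. Put $M=k^6/V_1$. The fibre of $Y_J\to Y_{J_0}$ is
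$$\{(A,\xi)\in\mathrm{Gr}(2,M)\times\mathbb P(M^*):\ \xi|_A=0\},$$
and $p_7$ identifies $\mathbb P(M^*)$ with $\mathbb P(W_7)=\mathbb P^4$.

*Step 1: the zeros of $p_2$.* By taking differences of consecutive coordinates, represent $A$ as a $2\times6$ matrix of rank two whose columns $d_j$ sum to zero. Up to signs, the components of $p_2$ are the determinants $\det(d_j,d_{j+1})$.

If they all vanish, each maximal cyclic run of nonzero columns spans a line. So there are two or three runs. Up to a cyclic shift, the matrix is then
$$(d,-d,0,d',-d',0)\qquad\text{or}\qquad(d,0,d',0,-d-d',0).$$
This gives $3+2=5$ points of $\mathrm{Gr}(2,5)$. Since $\mathrm{Gr}(2,5)$ has dimension $6$ and degree $5$, the six hyperplane sections meet transversally at these points.

For general $\Pi_2$, the surface $\Sigma=\{A:p_2(A)\in\Pi_2\}$ is therefore smooth at these five points. It is smooth elsewhere by Bertini's theorem. Thus $\Sigma$ is a quintic del Pezzo surface, with $K_\Sigma=-h$.

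*Step 2: a double cover.* Let $X\to\Sigma$ be the $\mathbb P^2$-bundle of pairs $(A,\xi)$, and let $\rho:X\to\mathbb P^4$ be the second projection. A fibre of $\rho$ is the intersection of the four-dimensional quadric $\mathrm{Gr}(2,\ker\xi)$ with four hyperplanes. So $\rho$ is surjective and generically of degree two. Together with the projective bundle formulas, this gives
$$K_X=-3h',\qquad h'^4=2,\qquad hh'^3=h^2h'^2=5 .$$

A positive-dimensional fibre of $\rho$ contains a line or a smooth conic of $\Sigma$. The surface $\Sigma$ has ten lines and five pencils of conics.

The planes $A$ on a line span a $3$-space in $M$, so each line lies in the fibres over a $\mathbb P^1$. The planes on a smooth conic span a space of dimension at least $4$: otherwise the conic would span a plane $\mathrm{Gr}(2,3)$, which would lie in the linear section $\Sigma$. So each smooth conic lies in at most one fibre. Hence $\rho$ is finite over the complement of a subset of dimension at most one.

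The preimage $\Sigma'$ of a general plane in $\mathbb P^4$ is therefore a smooth finite double cover of $\mathbb P^2$, with $K_{\Sigma'}=-h'$. Its branch curve is a smooth quartic. The preimage of a line in this plane is integral unless the line is one of the $28$ bitangents.

*Step 3: the generic fibre.* A general line $\mathbb P(\Pi_7)\subset\mathbb P^4$ misses the five planes $\mathbb P(A^\perp)$ with $p_2(A)=0$. So the general fibre of $\psi$ is the whole preimage of this line under $\rho$. Hence $F$ is an integral projective curve with $\deg h=5$ and $\deg h'=2$.

Suppose that $\nu=n(2h-5h')$ has a nonzero section on $F$. Then $\nu$ is trivial on $F$, and so on the general fibre of $\psi$. It is therefore trivial on the general member of a general pencil in $|h'|$ on a general $\Sigma'$.

By Step 2, all members of this pencil are integral. On the blow-up of its two base points, $\nu$ is thus linearly equivalent to a multiple of a fibre. That multiple is zero, because $\nu$ has degree zero on an exceptional curve. But on $\Sigma'$ we have $\nu\cdot h=-15n$. So $n=0$.

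Lemma 3.2 and Proposition 3.1 show that $H_\Phi$ is not Grosshans.

### Type $C_5$

Call an element of $GL_4(\mathbb C)$ a *reflection* if it is conjugate to $\operatorname{diag}(-1,1,1,1)$.

**Lemma 5.1.** *Five reflections whose product is scalar generate an infinite group.*

*Proof.* Suppose that $r_1\cdots r_5=\zeta$ and that the group is finite. Taking determinants gives $\zeta^4=-1$. After applying an automorphism of $\mathbb C$, we may assume $\zeta=e^{\pi i/4}$. Choose an invariant Hermitian norm.

The element $r_1r_2r_3=\zeta r_5r_4$ fixes a nonzero vector, so $r_5r_4$ has the eigenvalue $\zeta^{-1}$. Also, $r_5r_4$ fixes a plane pointwise and has determinant one. Its eigenvalues are therefore $1,1,\zeta,\zeta^{-1}$. By inversion and cyclic symmetry, the same holds for $r_1r_2$ and $r_3r_4$. Hence
$$\|r_1r_2r_3r_4-1\|\le2|\zeta-1|=4\sin(\pi/8)<1.6 .$$
But $r_1r_2r_3r_4=\zeta r_5$ has the eigenvalue $-\zeta$, and $|\zeta+1|=2\cos(\pi/8)>1.8$. This is a contradiction. ∎

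Let $G=Sp_{10}$ and $I=\{5\}$, so that $N$ is the space of symmetric $5\times5$ matrices. Let $\Phi_5$ consist of the diagonal positions. Then $p=(a_1^2,\dots,a_5^2)$, which has no zeros.

Take $J=\{1,4\}$ and $J_0=\emptyset$. Then $Y_J$ parametrizes a line $\langle a\rangle\subset k^5$ together with a hyperplane containing it.

Suppose that $H_\Phi$ is Grosshans. Take $k=\overline{\mathbb Q}$, and extend scalars in Proposition 3.1 along an embedding $k(S)\subset\mathbb C$. The curve $C=\{a:p(a)\in\Pi\}\subset\mathbb P^4$ is a smooth complete intersection of three quadrics. It is therefore a canonically embedded, non-hyperelliptic curve of genus $5$. The fibre $F$ is the bundle of hyperplanes in
$$\mathcal E=\mathcal O_C^{5}/\mathcal O_C(-1).$$
The finitely generated ring $R_F$ is graded by the lattice spanned by the tautological class $\xi$ and by $h=\mathcal O_C(1)=\det\mathcal E$.

*The monodromy is finite.* The bundle $\mathcal E$ is dual to the kernel of $H^0(K_C)\otimes\mathcal O_C\to K_C$. By Paranjape–Ramanan [PR], this kernel is stable for non-hyperelliptic $C$.

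Since $\deg h=8$, there is a line bundle $\eta$ with $\eta^{\otimes4}=h$. By Narasimhan–Seshadri [NS], the stable bundle $\mathcal E\otimes\eta^{-1}$ comes from a representation of $\pi_1(C)$ with image $\Delta\subset SU(4)$. Flat unitary bundles are nef, and their holomorphic sections are flat. Hence $D=4\xi-h$ is nef, and
$$H^0(F,nD)=(\operatorname{Sym}^{4n}\mathbb C^4)^\Delta .$$

Fix finitely many homogeneous generators of $R_F$, and let $x\in F$. The degrees of the generators that do not vanish at $x$ span a rational polyhedral cone. This cone contains every ample class of the lattice, so it contains $D$. Thus some positive multiple of $D$ has a section that does not vanish at $x$.

It follows that the homogeneous $\Delta$-invariants of positive degree have no common zero other than the origin. Finitely many of them then define a finite morphism that is constant on $\Delta$-orbits. So $\Delta$ is finite.

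*The contradiction.* The group $\Gamma_0=\{\pm1\}^5/\{\pm1\}$ acts on $C$ and $F$ by sign changes. The cover $C\to C/\Gamma_0=\mathbb P(\Pi)$ has five branch points, given by $a_j=0$. The inertia group at the $j$-th point is generated by the $j$-th sign change $\sigma_j$.

Since $\Delta$ is finite, some finite étale cover of $C$ trivializes $F$. Let $\tilde C$ be its Galois closure over $\mathbb P(\Pi)$, with Galois group $\Gamma$. It has the same five branch points. Choose inertia generators $\gamma_j\in\Gamma$ with $\gamma_1\cdots\gamma_5=1$. Each $\gamma_j$ maps to $\sigma_j\in\Gamma_0$.

The group $\Gamma$ acts on $\tilde C\times_CF\cong\tilde C\times\mathbb P^3$. Every morphism $\tilde C\to PGL_4$ is constant, so the action on $\mathbb P^3$ is given by a homomorphism $\Gamma\to PGL_4(\mathbb C)$.

The element $\gamma_j$ fixes a point of $\tilde C$ lying over some $a\in C$ with $a_j=0$. There $\sigma_j$ acts on $\mathbb C^5/\langle a\rangle$ as a reflection. So the image of $\gamma_j$ lifts to a reflection $r_j$.

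The product $r_1\cdots r_5$ is scalar. The group generated by the $r_j$ is finite, because its image in $PGL_4$ is finite and its determinants are $\pm1$. This contradicts Lemma 5.1 and completes the proof of Theorem B. ∎

## 6. Proof of Theorem C

A subset of a poset is *convex* if it contains every element lying between two of its elements. A convex subset is an interval in some linear extension. So by Corollary 2.2, the Grosshans property of $H_\prec$ passes to convex subposets.

The group $H_m$ corresponds to the *crown* on $\{1,\dots,m,1',\dots,m'\}$, with relations $i\prec j'$ for $i\ne j$. Each crown is a convex subposet of the next.

### Part 1

By Theorem A, $H_m$ is not Grosshans for $m\geq5$. It remains to prove that $H_4$ is Grosshans in characteristic zero.

Here $I=\{4\}$, and $Y$ is the product of two varieties of complete flags in $4$-space. We have $W=k^4$, $p=(a_1b_1,\dots,a_4b_4)$ and $\mu=\varpi_3+\varpi_5$. Let $\mathrm{Fl}$ be the five-dimensional variety of flags $\langle z\rangle\subset\Pi\subset W$ with $\dim\Pi=2$, and let $g_1,g_2$ be its two Plücker classes. Put
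$$X=\{(y,z,\Pi)\in Y\times\mathrm{Fl}:\ p(y)\in\Pi\}.$$
This is the zero scheme of a section of the rank-two bundle $(W/\Pi)\otimes\mu$.

Over $\{p\ne0\}\subset Y$, the fibre of $X$ is the blow-up of $\mathbb P(W)$ at $p(y)$. The rest of $X$ has dimension $(\dim Y-4)+5$. So $X$ is an irreducible local complete intersection of dimension $\dim Y+3$, in which $\{p=0\}$ has codimension two.

*Singularities.* Locally on $\mathrm{Fl}$, the plane $\Pi$ is a graph over two of the coordinates. So $X$ is smooth-locally isomorphic to the weighted cone in $\mathbb A^{12}$ given by
$$a_3b_3=t_1a_1b_1+t_2a_2b_2,\qquad a_4b_4=t_3a_1b_1+t_4a_2b_2 .$$
The section $t_2=t_3=0$ is a product of two normal toric hypersurfaces. It has dimension $8$ and rational singularities. In particular, $t_2,t_3$ is a regular sequence on the cone.

Rational singularities are preserved under deformation [El]. So the cone has rational singularities at its vertex, and hence everywhere. Being Gorenstein, $X$ has canonical singularities.

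*The anticanonical class.* By adjunction,
$$-K_X=\Big(2\sum_{j\ne4}\varpi_j+2g_1+3g_2\Big)-(g_2+2\mu)=2(\varpi_1+\varpi_2+\varpi_6+\varpi_7+g_1+g_2).$$
This is the pullback of an ample class under the map that forgets the lines $\langle a\rangle$ and $\langle b\rangle$.

That map is generically finite. Indeed, for general two-dimensional members $A,A'$ of the two flags, $p$ embeds $\mathbb P(A)\times\mathbb P(A')$ as a smooth quadric in $\mathbb P(W)$. A general line $\mathbb P(\Pi)$ meets this quadric in two points. So $-K_X$ is nef and big.

Thus $X$ is of Fano type. By [BCHM, Corollary 1.3.2], a small $\mathbb Q$-factorialization of $X$ is a Mori dream space. In particular, the ring
$$\bigoplus_{\lambda\in\Lambda,\ c,d\in\mathbb Z}H^0\big(X,\ \lambda+cg_1+d(g_2-\mu)\big) \tag{4}$$
is finitely generated.

*Identification of the ring.* By normality, sections can be computed over $\{p\ne0\}$. There $g_2-\mu$ equals $g_1$ minus the exceptional divisor. So the sections in (4) are the forms of degree $c+d$ in $z$, with coefficients in $H^0(Y,\lambda)$, that vanish to order at least $d$ at $z=p(y)$.

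This vanishing condition says exactly that the degree in the direction $p(y)$ is at most $c$. By (1), the ring (4) is $R(H_4)$. Hence $H_4$ is Grosshans. ∎

### Part 2

We use the theorem of Kleitman and Rothschild [KR]. For all but a proportion $o(1)$ of the partial orders on $\{1,\dots,n\}$, there is a partition into sets $L_1,L_2,L_3$, each of size at least $n/5$, such that the order is generated by relations from $L_1$ to $L_2$ and from $L_2$ to $L_3$.

Fix one of the at most $3^n$ such partitions. Different choices of the two sets of relations give different orders, so the number of choices is at most the total number of orders.

Choose the relations uniformly at random, and fix $\lfloor n/25\rfloor$ disjoint five-element subsets in each of $L_1$ and $L_2$. Each pair of subsets, one from each layer, induces the crown of $H_5$ with probability at least $2^{-25}$. These events are independent. Such a crown is convex, so by Theorem A its presence implies that $H_\prec$ is not Grosshans.

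The proportion of orders for which $H_\prec$ is Grosshans is therefore at most
$$o(1)+3^n\,(1-2^{-25})^{\lfloor n/25\rfloor^2},$$
which tends to $0$. ∎
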